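\documentclass[10pt]{amsart}
\usepackage[margin=2.5cm]{geometry}
\usepackage{amsmath,amssymb,amsthm,mathrsfs,hyperref}
\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem*{thma}{Theorem A}
\newtheorem*{thmb}{Theorem B}
\newtheorem*{thmc}{Theorem C}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lm}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem{rmk}{Remark}
\newcommand{\GL}{\mathrm{GL}}
\newcommand{\SL}{\mathrm{SL}}
\newcommand{\As}{\operatorname{As}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\Nm}{\operatorname{N}}
\newcommand{\diag}{\operatorname{diag}}
\newcommand{\Ad}{\operatorname{Ad}}
\newcommand{\re}{\operatorname{Re}}
\newcommand{\A}{\mathbb A}
\newcommand{\C}{\mathbb C}
\newcommand{\R}{\mathbb R}
\newcommand{\Q}{\mathbb Q}
\newcommand{\Z}{\mathbb Z}
\newcommand{\cO}{\mathcal O}
\newcommand{\cR}{\mathcal R}
\newcommand{\cW}{\mathscr W}
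\newcommand{\cS}{\mathfrak S}
\newcommand{\tp}{{}^t}
\newcommand{\wh}{\widehat}
\newcommand{\wt}{\widetilde}

\title{Twisted Asai $L$-functions for $\GL_n\times\GL_2$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $E/F$ be a CM extension and $\pi$ a cuspidal representation of $\GL_n(\A_E)$, with $n$ arbitrary. Let $\tau$ be the base change to $F$ of a holomorphic newform with trivial character, and assume that $\tau$ has no supercuspidal component. We prove that the twisted Asai $L$-function $L(s,\As\pi\otimes\tau)$, of degree $2n^2$, continues meromorphically and satisfies the functional equation predicted by the Weil--Deligne representations. It is entire when $\pi$ is regular algebraic and conjugate self-dual and $\tau$ comes from a semistable elliptic curve. The proof derives the functional equation from the automorphy of $\tau$ over the totally real extensions of $F$ of degree at most $n$.
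\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

\subsection{Main results}
Let $F$ be a totally real number field and $E$ a totally imaginary quadratic extension of $F$. Let $\pi$ and $\tau$ be unitary cuspidal automorphic representations of $\GL_n(\A_E)$ and $\mathrm{PGL}_2(\A_F)$. For a place $v$ of $F$, let $\phi_{\pi_v}$ and $\phi_{\tau_v}$ be their Langlands parameters. We write $\As\phi_{\pi_v}$ for the tensor induction of $\phi_{\pi_v}$ from $E_v$ to $F_v$. It has dimension $n^2$, and it is the tensor product of the two parameters above $v$ when $v$ splits. Put
\[
L(s,\As\pi\otimes\tau)=\prod_vL(s,\As\phi_{\pi_v}\otimes\phi_{\tau_v}),\qquad
\varepsilon(s,\As\pi\otimes\tau)=\prod_v\varepsilon(s,\As\phi_{\pi_v}\otimes\phi_{\tau_v},\psi_v),
\]
where $v$ runs over all places and $\psi$ is a non-trivial character of $\A_F/F$. The first product converges for $\re(s)\gg0$.

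For $n=2$ this $L$-function has an integral representation (\cite{Gar87}, \cite{PSR87}), and Chen, Cheng and Ishikawa \cite[Theorem D]{CCI} proved that the integral yields the above local factors, up to an explicit normalization. In this article we treat arbitrary $n$, where no integral representation is known and the continuation itself has to be established. We impose no condition on $\pi$, and the following conditions on $\tau$.
\begin{itemize}
\item[(H1)] For each real place $v$, $\tau_v$ is a discrete series representation, of weight $k_v\in2\Z_{>0}$.
\item[(H2)] For each finite place $v$, $\tau_v$ is not supercuspidal.
\item[(H3)] For each totally real extension $K/F$ of degree at most $n$, there is a cuspidal representation $\tau_K$ of $\GL_2(\A_K)$ which is the base change of $\tau$ at every place.
\end{itemize}

\begin{thma}[\S\,\ref{SS:proof}]
Assume {\rm(H1)--(H3)}. Then $L(s,\As\pi\otimes\tau)$ has a meromorphic continuation to $\C$, and
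\[
L(s,\As\pi\otimes\tau)=\varepsilon(s,\As\pi\otimes\tau)\,L(1-s,\As\pi^\vee\otimes\tau).
\]
If $S$ is a sufficiently large finite set of places, then $L^S(s,\As\pi\otimes\tau)$ has only finitely many poles in $\re(s)\ge1/2$.
\end{thma}

\begin{rmk}\label{R:BC}
Condition (H3) follows from (H1) in two cases. In both, compatibility at the ramified places comes from local-global compatibility for Hilbert modular forms.
\begin{itemize}
\item[(1)] It holds for every $n$ if $\tau$ is a base change from $\Q$. Indeed, Dieulefait \cite[Theorem 1.2]{Die15} proved that every newform of weight at least $2$ has a base change to every totally real field.
\item[(2)] It holds for every $\tau$ if $n\le4$. The Galois closure of $K/F$ is then totally real and solvable, and one applies solvable base change and descent \cite[Lemma 2.2.2]{BLGGT}.
\end{itemize}
\end{rmk}

For a real place $v$, the representation $\pi_v$ of $\GL_n(\C)$ is induced from characters
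\begin{equation}\label{E:mu}
\mu_j(z)=(z\bar z)^{a_j}(z/|z|)^{l_j},\qquad l_j\in\Z,\quad|\re(a_j)|<1/2\qquad(1\le j\le n).
\end{equation}

\begin{thmb}[\S\,\ref{SS:proof}]
Assume {\rm(H1)--(H3)}, and that $\pi_v$ is tempered for all $v$. Then $L(s,\As\pi\otimes\tau)$ has only finitely many poles. It is entire if $|l_i-l_j|\ge k_v$ for all real $v$ and all $i\ne j$.
\end{thmb}

\begin{thmc}[\S\,\ref{SS:proof}]
Let $\tau$ be the base change to $F$ of the representation attached to an elliptic curve over $\Q$ which is semistable over $F$. Let $\pi$ be regular algebraic and conjugate self-dual, of any rank $n$. Then $L(s,\As\pi\otimes\tau\otimes\omega)$ is entire and satisfies the expected functional equation, for every unitary Hecke character $\omega$ of $F$.
\end{thmc}

\begin{rmk}
\begin{itemize}
\item[(1)] For $n=3$, the continuation and a functional equation are given by the Langlands--Shahidi method on the group ${}^2E_6$ (\cite{Sha88}). For dihedral $\tau$, quadratic base change reduces the problem to Rankin--Selberg or untwisted Asai $L$-functions. For $n\ge4$ the twisted Asai representation does not occur in the Langlands--Shahidi lists, and we know of no result in the literature for general $\pi$ and non-dihedral $\tau$.
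\item[(2)] Theorem C includes the adjoint $L$-function of a unitary group twisted by an elliptic curve. The corresponding Galois representation has a Hodge--Tate weight of multiplicity at least $n$, so potential automorphy theorems for regular weights do not apply to it.
\item[(3)] We do not prove that $\As\pi$ is automorphic. The converse theorem would require twists of much larger rank.
\end{itemize}
\end{rmk}

\subsection{Structure of the article}
At each place, $\tau_v$ is attached to a character $\chi_v$ of a quadratic algebra $D_v$, equal to $F_v\times F_v$ or $\C$. The local factor of $\As\pi\otimes\tau$ is therefore given by a Flicker integral over $\GL_n(D_v)$. The pairs $(D_v,\chi_v)$ do not come from a global pair, so the product of these integrals is not an automorphic period. We sum it over $\pi$ by the Kuznetsov formula. We then transform the geometric side, in $n-1$ steps, into a sum of values of cusp forms in $\tau_K$, where $K$ runs over totally real algebras of degree $n$. Each step combines one step of the Euclidean algorithm with the automorphy of $\tau_K$ in smaller degree. In the final sum, the functional equation is the invariance of a cusp form under the Weyl element.

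In \S\,\ref{S:orb} we prove the local identities behind this transformation. In \S\,\ref{S:zeta} we show that the test functions allowed there suffice to make the local zeta integrals non-zero, first in the non-archimedean and then in the archimedean case. The summation formula and Theorems A--C are proved in \S\,\ref{S:global}.

Several ideas come from earlier work. Our orbital integrals are a variant of those of Jacquet and Rallis \cite{JR11}. Induction on the rank, combined with the Weil representation in the vector variable, was used for such integrals by Beuzart-Plessis \cite{BP21b} and W.~Zhang \cite{Zha21}. Substituting the Satake parameters of a cusp form for an automorphic character is the principle of Ikeda's lifting \cite{Ike01}. Jacquet and Zagier \cite{JZ87} related adjoint $L$-functions to zeta functions of field extensions through a trace formula. Herman \cite{Her12} and Sakellaridis \cite{Sak19} obtained the functional equation of the standard $L$-function of $\GL_2$ from the Kuznetsov formula.

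\subsection{Notation}\label{SS:not}
Write $E=F(\xi)$ with $\delta=\xi^2\in F$, and put $\psi_E(a+b\xi)=\psi(b)$. For real $v$ we identify $E_v$ with $\C$ so that $\xi\in i\R_{>0}$. Let $\lambda_v=\lambda_{E_v/F_v}(\psi_v)$ be the Langlands constant and $\lambda_\infty=\prod_{v\mid\infty}\lambda_v$. Recall that $\prod_v\lambda_v=1$.

Define an $F_v$-subalgebra $D_v$ of $E_v\times E_v$ and a character $\chi_v$ of $D_v^\times$ by
\[
\begin{array}{lll}
D_v=F_v\times F_v,&\chi_v(a,b)=\mu_v(a/b)&\text{if $v$ is finite},\\[2pt]
D_v=\{(z,\bar z):z\in\C\},&\chi_v(z,\bar z)=(|z|/z)^{k_v-1}&\text{if $v$ is real}.
\end{array}
\]
Here $\mu_v$ is chosen so that $\tau_v$ is a subquotient of $\operatorname{Ind}(\mu_v,\mu_v^{-1})$. The restriction of $\chi_v$ to $F_v^\times$ is trivial for finite $v$ and is the sign character for real $v$. We have $\chi_v(b,a)=\chi_v(a,b)^{-1}$ and $E_v\times E_v=D_v\oplus\xi D_v$. For $x=(a,b)\in D_v$ put $\tr x=a+b$, $\Nm x=ab$ and $|x|_D=|ab|_F$. The two components of a vector or matrix over $E_v\times E_v$ carry the subscripts $1$ and $2$.

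Put $G_n=\GL_n(E_v)$, $H_n=\GL_n(D_v)\subset G_n\times G_n$, and $\nu(\gamma)=|\det\gamma|_E^{1/2}$ for $\gamma\in G_n$. The group $G_n\times G_n$ acts on $G_n$ by
\[
h\cdot\gamma=h_1\gamma\,\tp h_2,
\]
and $\nu(h\cdot\gamma)=|\det h|_D\,\nu(\gamma)$ for $h\in H_n$. Let $N$ and $N^-$ be the upper and lower triangular unipotent subgroups of $G_n$, and $N_D$ and $N_D^-$ those of $H_n$. We regard $\psi_E$ as a character of $N$ and of $N^-$ through the sum of the entries next to the diagonal. Vectors are columns, $e_n=\tp(0,\dots,0,1)$, and $w_n$ is the antidiagonal permutation matrix.

Schwartz spaces are denoted by $\cS$. For $\Phi\in\cS(D_v^n)$ put $\wh\Phi(z)=\int\Phi(m)\psi(\tr(\tp zm))\,dm$, with the self-dual measure. At finite places, the maximal compact subgroup of $H_n$ has volume one.

\section{Orbital integrals}\label{S:orb}
In this section and the next we fix a place $v$ and omit it from the notation. Everything in this section also holds with $\chi^{-1}$ in place of $\chi$, with the same constants.

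\subsection{Orbital integrals as Whittaker functions}
Every $\gamma\in G_n$ is uniquely of the form $B+\xi A$, where $A,B\in M_n(F)$ if $v$ is finite, and $A,B$ are Hermitian if $v$ is real. We call $xA+B$ the pencil of $\gamma$. Let $\Omega_n=G_n$ if $v$ is finite, and let $\Omega_n$ be the set of $\gamma$ with $A$ positive definite if $v$ is real. In the real case all principal minors of $\gamma\in\Omega_n$ are non-zero.

The group $H_n$ acts on $\Omega_n\times D^n$. For a point $(\gamma,m)$ with $\det A\ne0$, put
\begin{gather*}
X=(-BA^{-1},-\tp B\,\tp A^{-1})\in M_n(D),\qquad P(x)=\det(x-X_1)\in F[x],\\
r(x)=\tp m_2(xA+B)^{-1}m_1\in F(x),\qquad\Delta(\gamma,m)=\det(m,Xm,\dots,X^{n-1}m)\in D.
\end{gather*}
An element $h\in H_n$ fixes $P$ and $r$ and multiplies $\Delta$ by $\det h$. Since $\det\gamma=P(\xi)\det A$, we have
\begin{equation}\label{E:detA}
|\det A|_F=\nu(\gamma)\,|P(\xi)|_E^{-1/2}.
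\end{equation}
If $v$ is real, then $X_1$ is diagonalizable with real eigenvalues, so $P$ is separable as soon as $\Delta\neq0$.

Suppose that $P$ is separable. Let $K=F[x]/(P)$, and let $\vartheta$ be the class of $x$, acting on $D^n$ by $X$. There is a unique $y=y(\gamma,m)\in K$ with
\[
r(x)=\tr_{K/F}\bigl(y/(x-\vartheta)\bigr),\qquad\text{and then}\qquad\tr_{K/F}(y)=\tp m_2A^{-1}m_1.
\]
Using $H_n$ we can make $A=1$, and make $X_1$ a companion matrix ($v$ finite) or a diagonal matrix ($v$ real). This gives the following facts.
\begin{itemize}
\item The elements $\gamma\in\Omega_n$ with polynomial $P$ form a single closed orbit.
\item The module $D^n$ with the form $y(\gamma,\cdot)$ is isomorphic to $K\otimes D$ with its norm form $\Nm$. The stabilizer of $\gamma$ is the group $T$ of elements of norm one in $K\otimes D$.
\item $\Delta(\gamma,tm)=\Nm_{K\otimes D/D}(t)\Delta(\gamma,m)$ for $t\in K\otimes D$, and $\Delta\in D^\times$ if and only if $y\in K^\times$.
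\end{itemize}
Let $\cR_n$ be the set of pairs $(P,y)$ with $P$ monic separable of degree $n$, $P(\xi)\in E^\times$ and $y\in K^\times$. If $v$ is real, we also require that $K\simeq\R^n$ and that all components of $y$ be positive. We identify $(P,y)$ with the rational function $r$. Each $r\in\cR_n$ is the invariant of exactly one orbit, and this orbit is free.

A \emph{test function} is a smooth function $\Psi$ on $\Omega_n\times D^n$ which is compactly supported in $\gamma$ and Schwartz in $m$. We extend it by zero to $G_n\times D^n$. For finite $v$, the \emph{basic} test function is the characteristic function of $\GL_n(\cO_E)\times\cO_D^n$. If $(\gamma,m)$ has invariant $r\in\cR_n$, put
\[
O(r,\Psi)=O_\chi(r,\Psi)=\chi(\Delta(\gamma,m))\,J(\gamma,m;\Psi),\qquad
J(\gamma,m;\Psi)=\int_{H_n}\Psi(h\cdot\gamma,hm)\chi(\det h)\,dh.
\]
Let $\wh\Psi$ be the Fourier transform in the second variable. Where $\det A\ne0$, define
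\[
\Psi'(\gamma,m)=\Psi\bigl(\gamma,(\tp A^{-1}m_2,A^{-1}m_1)\bigr).
\]
The integral $O((P,y),\Psi)$ involves only those $\gamma$ whose polynomial is $P$. By \eqref{E:detA}, $\Psi'$ has the properties of a test function on that set, so the rest of this subsection applies to $\Psi'$ as well.

For fixed $\gamma$, the Weil representation $\omega$ of $\SL_2(K)$, for the form $y(\gamma,\cdot)$ and the character $\psi\circ\tr_{K/F}$, acts in the variable $m$ (\cite[Proposition 1.3]{JL70}). Let $w=\left(\begin{smallmatrix}0&1\\-1&0\end{smallmatrix}\right)$. Put $\epsilon=1$ if $v$ is finite and $\epsilon=\lambda_v$ if $v$ is real. Then $\omega(w)$ is $\epsilon^n$ times the Fourier transform for the quadratic form $\tp m_2A^{-1}m_1$, so
\begin{equation}\label{E:weil}
\omega(w)\Psi=\epsilon^n|\det A|_F^{-1}(\wh\Psi)',\qquad\omega(w)\Psi'=\epsilon^n|\det A|_F\,\wh\Psi.
\end{equation}

Put $\chi_K=\chi\circ\Nm_{K\otimes D/D}$ and $a(y)=\diag(y,1)$. By \cite[\S\S\,3, 5]{JL70}, each $\Phi\in\cS(K\otimes D)$ gives a Whittaker function on $\mathrm{PGL}_2(K)$ by
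\begin{equation}\label{E:JL}
W(a(\Nm t)g)=|\Nm t|_K^{1/2}\int_T(\omega(g)\Phi)(tt')\chi_K(tt')\,dt'\qquad\bigl(t\in(K\otimes D)^\times,\ g\in\SL_2(K)\bigr),
\end{equation}
and $W(a(y)g)=0$ if $y$ is not a norm. Let $\cW_K$ be the space of these functions. If $\tau$ is not special, they lie in the Whittaker model $\cW(\tau_K)$ of the base change of $\tau$. If $\tau$ is special, then $\cW_K$ is the tensor product, over the factors of $K$, of the Whittaker models of the reducible principal series which contain the special representation as a subrepresentation.

\begin{lm}\label{L:whit}
For given $\Psi$ and $P$ there is $W_P\in\cW_K$ such that, whenever $(P,y)\in\cR_n$,
\[
W_P(a(y))=|y|_K^{1/2}O((P,y),\Psi),\qquad W_P(a(y)w)=|y|_K^{1/2}O((P,y),\omega(w)\Psi).
\]
\end{lm}

\begin{proof}
Fix $\gamma_0$ with polynomial $P$, and identify $D^n$ with $K\otimes D$. Since the orbit of $\gamma_0$ is closed, there is $c\in C_c^\infty(H_n)$ such that $\int_Tc(ht)\,dt=1$ whenever $\Psi(h\cdot\gamma_0,\cdot)\ne0$. The function
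\[
\Phi_P(m)=\chi(\Delta(\gamma_0,1))\int_{H_n}c(h)\Psi(h\cdot\gamma_0,hm)\chi(\det h)\,dh
\]
is Schwartz, and $O((P,\Nm t),\Psi)=\int_T\Phi_P(tt')\chi_K(tt')\,dt'$. Each $h$ is an isometry from $y(\gamma_0,\cdot)$ to $y(h\cdot\gamma_0,\cdot)$, so the map $\Psi\mapsto\Phi_P$ commutes with $\omega(w)$. Take $\Phi=\Phi_P$ in \eqref{E:JL}.
\end{proof}

We call $\Psi$ \emph{admissible} if $W_P\in\cW(\tau_K)$ for every $P$. This property is preserved by $\omega(w)$, and it is automatic unless $\tau$ is special.

\begin{lm}\label{L:special}
Let $\mu=\eta|\cdot|_F^{1/2}$ with $\eta^2=1$. If $P$ is separable and $\Delta_1(\gamma,m)\ne0$, then $J(\gamma,m;\Psi)$ converges absolutely. The function $\Psi$ is admissible if and only if $J(\gamma,m;\Psi)=0$ at all such points with $\Delta_2(\gamma,m)=0$. For $\mu=\eta|\cdot|_F^{-1/2}$ the same holds with the indices interchanged.
\end{lm}

\begin{proof}
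Keep the notation of the last proof. We may assume $\gamma=\gamma_0$ and $m=(1,y)$ with $y\in K$. Up to a non-zero constant, $J$ equals $\int_K\Phi_P(t,y/t)\,dt$, with additive Haar measure. This converges absolutely and is continuous in $y\in K$. For $y\in K^\times$ it is a constant multiple of $\eta(\Nm_{K/F}y)W_P(a(y))$.

If $K$ is a field, then $W\in\cW_K$ is determined by the function $W(a(y))$. Near $0$ this function is $\eta(\Nm_{K/F}y)(c_1|y|_K+c_2)$, and the special subrepresentation is defined by $c_2=0$ (\cite[\S\,3]{JL70}). Apply this to each factor of $K$. It follows that $W_P\in\cW(\tau_K)$ exactly when $J$ vanishes for all $y\in K\setminus K^\times$.
\end{proof}

\subsection{Descent}\label{SS:descent}
Let $n\ge2$. For $u\in(E\times E)^{n-1}$ put $\mathbf n(u)=\left(\begin{smallmatrix}1_{n-1}&0\\\tp u&1\end{smallmatrix}\right)$. For $\gamma\in G_{n-1}$ and $d\in E^\times$ put
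\[
[\gamma,u,d]=\mathbf n(u)\cdot\diag(\gamma,d)=\begin{pmatrix}\gamma&\gamma u_2\\\tp u_1\gamma&\tp u_1\gamma u_2+d\end{pmatrix}.
\]
We embed $H_{n-1}$ in $H_n$ as the upper left block. Then $h'\cdot[\gamma,u,d]=[h'\cdot\gamma,\tp h'^{-1}u,d]$ for $h'\in H_{n-1}$.

For $m$ in the open orbit $H_ne_n\subset D^n$, choose $h_m\in\SL_n(D)$ with $h_me_n=m$. If $v$ is finite, we take $h_m$ locally constant in $m$, and integral when $m$ is primitive. If $v$ is real, we use smooth local sections and a partition of unity, which we suppress from the notation. Let $du$ be the self-dual measure on $D^{n-1}$. Comparison with the additive measure on $M_n(D)$ gives
\begin{equation}\label{E:haar}
dh=dm\,du\,dh'\qquad\text{for }h=h_m\mathbf n(u)h',
\end{equation}
for a suitable additive Haar measure $dm$. For a test function $\Psi$ of rank $n$ and $d\in E^\times$, define
\[
\Xi_d(\gamma,z)=\int_{D^n}\int_{D^{n-1}}\Psi\bigl(h_m\cdot[\gamma,u+\xi z,d],m\bigr)\,du\,dm,\qquad\Psi_d(\gamma,\cdot)=\nu(\gamma)\,\wh\Xi_d(\gamma,\cdot).
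\]

We compute the invariants of the point $([\gamma,\xi z,d],e_n)$, where $\gamma=B+\xi A$, $\det A\ne0$ and $z\in D^{n-1}$. Put $m=(Az_2,\tp Az_1)$, so that $\Xi_d(\gamma,z)=\Xi_d'(\gamma,m)$. Let $X,P,r,\Delta$ refer to $(\gamma,m)$. The upper right block of the pencil of $[\gamma,\xi z,d]$ is $\delta Az_2+xBz_2$. Acting by $\mathbf n(u)$ with $u=(-\tp A^{-1}\,\tp Bz_1,-A^{-1}Bz_2)\in D^{n-1}$ fixes $e_n$ and changes the pencil to
\[
\begin{pmatrix}xA+B&b_1\\\tp b_2&\alpha x+\beta\end{pmatrix},\qquad b=(\delta-X^2)m,\quad\alpha,\beta\in F.
\]
Let $r_b$ be the invariant of $(\gamma,b)$. If $r=(P,y)$, then $r_b=(P,(\delta-\vartheta^2)^2y)$. By the formula for the Schur complement, our point has invariant
\begin{equation}\label{E:euclid}
r^\sharp(x)=\frac1{\alpha x+\beta-r_b(x)},\qquad\text{where }\ \alpha\xi+\beta=d+r_b(\xi).
\end{equation}
Thus $r^\sharp$ is determined by $(d,r)$. If $\alpha\ne0$, the polynomial of our point is $P^\sharp=P/(\alpha r^\sharp)$, and its determinant is
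\begin{equation}\label{E:delta}
\Delta^\sharp=\pm\alpha^{1-n}\det(b,Xb,\dots,X^{n-2}b)=\pm\alpha^{1-n}\Nm_{E/F}(P(\xi))\,\Delta,
\end{equation}
with signs depending only on $n$.

\begin{lm}\label{L:descent}
\begin{itemize}
\item[(1)] $\Xi_d$ and $\Psi_d$ are test functions of rank $n-1$. They are basic if $\Psi$ is basic, $\psi$ is unramified, and $2$, $\delta$, $d$ are units.
\item[(2)] Let $r\in\cR_{n-1}$. If $r^\sharp\in\cR_n$, then $O(r^\sharp,\Psi)=\pm O(r,\Xi_d')$. The sign is $+$ for finite $v$ and depends only on $n$ for real $v$. If $v$ is real and $r^\sharp\notin\cR_n$, then $O(r,\Xi_d')=0$.
\item[(3)] If $\Psi$ is admissible, then so are $\Xi_d'$ and $\Psi_d$.
\end{itemize}
\end{lm}

\begin{proof}
(1) In the integral defining $\Xi_d$, the matrix $g=h_m\cdot[\gamma,u+\xi z,d]$ stays in a compact subset of $\Omega_n$, and $\tp m_2g^{-1}m_1=1/d$. This confines $m$ to a compact subset of $H_ne_n$. For finite $v$ we use here that $m$ is bounded. For real $v$ we use that $g^{-1}$ has definite imaginary part. Hence $[\gamma,u+\xi z,d]$ stays in a compact subset of $\Omega_n$. As $d$ is fixed, $(\gamma,u,z)$ stays in a compact subset of $\Omega_{n-1}\times D^{n-1}\times D^{n-1}$. In the unramified case, the integrand is the characteristic function of the set where $m$ is primitive, $\gamma\in\GL_{n-1}(\cO_E)$, and $u,z$ are integral.

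(2) By \eqref{E:haar},
\begin{equation}\label{E:J}
J([\gamma,\xi z,d],e_n;\Psi)=J(\gamma,m;\Xi_d')
\end{equation}
whenever the left side converges absolutely. Together with \eqref{E:delta}, this gives the first assertion; for real $v$, note that $\alpha>0$ when $r^\sharp\in\cR_n$. If $v$ is real and $O(r,\Xi_d')\ne0$, then $[\gamma,\xi z,d]\in\Omega_n$. Hence $\alpha>0$ and $\Delta^\sharp\ne0$, so $r^\sharp\in\cR_n$.

(3) We may assume $\mu=\eta|\cdot|_F^{1/2}$. Let $(\gamma,m)$ satisfy $\Delta_1\ne0=\Delta_2$, with $P$ separable. The function $\Xi_d$ is unchanged when $d$ is moved slightly, and such moves make $(\alpha,\beta)$ fill an open subset of $F^2$. We may therefore assume that $\alpha\ne0$, and that the zeros of $\alpha x+\beta-r_b$ are simple and are not roots of $P$. Then $P^\sharp$ is separable, and $\Delta_1^\sharp\ne0=\Delta_2^\sharp$ by \eqref{E:delta}. Lemma \ref{L:special} and \eqref{E:J} give $J(\gamma,m;\Xi_d')=0$. So $\Xi_d'$ is admissible, and so is $\Psi_d$ by \eqref{E:detA} and \eqref{E:weil}.
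\end{proof}

The same descent computes Kloosterman integrals. For a diagonal matrix $t\in G_n$ put
\[
I(t,\Psi)=I_\chi(t,\Psi)=\int_{H_n/N_D^-}\Bigl(\int_{N^-\times N^-}\Psi(h\mathbf n\cdot t,he_n)\psi_E(\mathbf n_1)\psi_E(\mathbf n_2)\,d\mathbf n\Bigr)\chi(\det h)\,dh.
\]
On each coordinate $u+\xi z$ of $N^-\times N^-$ we use the product of the self-dual measures $du$ and $dz$.

\begin{lm}\label{L:kloost}
The outer integral converges absolutely. For $n\ge2$,
\[
I(\diag(t',d),\Psi)=\nu(t')^{-1}I(t',\Psi_d).
\]
For $n=1$, we have $I(\alpha\xi+\beta,\Psi)=O(r,\Psi)$ if $r=1/(\alpha x+\beta)$ lies in $\cR_1$.
\end{lm}

\begin{proof}
For $n=1$, use the point $(\alpha\xi+\beta,1)$ in the definition of $O$. Let $n\geq2$. Write $h=h_mh'$ and $\mathbf n=\mathbf n(u_0)\mathbf n'$, with $h'$ and $\mathbf n'$ of rank $n-1$. By \eqref{E:haar}, the measure on $H_n/N_D^-$ is $|\det h'|_D^{-1}dm\,dh'$. Substitute $\tp h'^{-1}u_0=u+\xi z$. The Jacobian is $|\det h'|_D^2$, and the character of $\mathbf n(u_0)$ becomes $\psi(\tr(\tp zh'e_{n-1}))$. The integrals over $m$, $u$ and $z$ therefore give
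\[
|\det h'|_D\,\wh\Xi_d(h'\mathbf n'\cdot t',h'e_{n-1})=\nu(t')^{-1}\Psi_d(h'\mathbf n'\cdot t',h'e_{n-1}).
\]
Since $m$ stays in a compact set, convergence follows by induction on $n$.
\end{proof}

\subsection{Duality}
The map $\gamma\mapsto\gamma^*=-\tp\gamma^{-1}$ is an involution of $\Omega_n$, and $(h\cdot\gamma)^*=\tp h^{-1}\cdot\gamma^*$. Define a test function $\Psi^*$ by
\[
\Psi^*(\gamma^*,z)=\nu(\gamma)^{-1}\wh\Psi(\gamma,z).
\]
For $r=(P,y)$ put $r^*(x)=\tr_{K/F}\bigl((\vartheta^2-\delta)y/(x+\vartheta)\bigr)$. The map $r\mapsto r^*$ is a bijection of $\cR_n$.

\begin{lm}\label{L:dual}
We have
\[
O_\chi(r,\omega(w)\Psi)=\epsilon^n\chi(-1)^{\binom n2}|P(\xi)|_E^{1/2}\,O_{\chi^{-1}}(r^*,\Psi^*).
\]
If $\Psi$ is admissible for $\chi$, then $\Psi^*$ is admissible for $\chi^{-1}$.
\end{lm}

\begin{proof}
Since $\gamma=(\xi-X_1)A$, the pencil of $-\gamma^{-1}$ is $A^{-1}(X_1^2-\delta)^{-1}(x+X_1)$. Put $z=(\tp A^{-1}m_2,A^{-1}m_1)$. It follows that $(\gamma^*,z)$ has invariant $r^*$, and that
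\[
\Delta(\gamma^*,z)=(-1)^{\binom n2}(\det A)^{-1}\bigl(\Delta_2(\gamma,m),\Delta_1(\gamma,m)\bigr).
\]
The formula now follows from \eqref{E:detA} and \eqref{E:weil}. It shows that the Whittaker function attached to $\Psi^*$ and $\pm P(-x)$ is a multiple of a translate of $W_P$. This gives the last assertion.
\end{proof}

\section{Twisted Asai local zeta integrals}\label{S:zeta}

\subsection{Definition and functional equation}
From now on $n\ge2$. Let $\cW$ be the Whittaker model of the representation $\pi\boxtimes\pi$ of $G_n\times G_n$, for the character $\psi_E^{-1}$ in each variable. For real $v$ we use the completed tensor product of smooth representations. For $W\in\cW$ and $\Phi\in\cS(D^n)$ put
\[
Z(s,W,\Phi,\chi)=\int_{N_D\backslash H_n}W(g)\Phi(\tp ge_n)\chi(\det g)|\det g|_D^s\,dg,\qquad\wt W(g)=W(w_n\tp g^{-1}).
\]
For finite $v$ this is a product of two Flicker integrals. For real $v$ it is a Rankin--Selberg integral over $\C$ (\cite{Jac09}). It converges for $\re(s)\gg0$ and is meromorphic in $s$. For normalized unramified data it equals $L(s,\As\pi\otimes\mu)L(s,\As\pi\otimes\mu^{-1})=L(s,\As\pi\otimes\tau)$ (\cite{Fli88}).

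We recall the local functional equation from \cite{BP21a}; the case $n=2$ is \cite[Theorem A]{CCI}. Let $E'/F'$ be a quadratic semisimple algebra over a local field of characteristic zero, and let $\varrho\in E'^\times$ have trace zero. The Flicker integrals of a generic representation $\Pi$ of $\GL_n(E')$, formed with the character $\psi'(\tr_{E'/F'}(\varrho\,\cdot))$, satisfy
\[
Z(1-s,\wt W,\wh\Phi)=\omega_\Pi(\varrho)^{n-1}|\varrho|_{E'}^{\binom n2(s-1/2)}\lambda_{E'/F'}(\psi')^{-\binom n2}\gamma(s,\As\Pi,\psi')Z(s,W,\Phi).
\]
Here $\omega_\Pi$ is the central character, and $\gamma$ is the factor defined by the Weil--Deligne representation.

Apply this to $(E\times E)/D$ with $\varrho=-1/(2\xi)$. The twist by $\chi$ contributes $\chi(-\varrho^2)^{\binom n2}=1$. For real $v$, induction from $\C$ to $\R$ multiplies the gamma factor by $\lambda_v^{n^2}$. Hence
\begin{equation}\label{E:LFE}
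Z(1-s,\wt W,\wh\Phi,\chi^{-1})=\omega_\pi(\varrho)^{2n-2}|\varrho|_E^{n(n-1)(s-1/2)}\lambda_v^{-n_v}\gamma(s,\As\pi\otimes\tau,\psi)Z(s,W,\Phi,\chi),
\end{equation}
where $n_v=n^2-n$ for finite $v$ and $n_v=n^2$ for real $v$.

Fix a non-zero bilinear form $\mathfrak b$ on $\pi^\vee$ with $\mathfrak b(gx,\tp g^{-1}x')=\mathfrak b(x,x')$. It is unique up to a scalar. For $f\in C_c^\infty(G_n)$, the form $(x,x')\mapsto\mathfrak b(x,\pi^\vee(f)x')$ is a vector of $\pi\boxtimes\pi$. Let $W_f\in\cW$ be its Whittaker function. The map $f\mapsto W_f$ is equivariant, when $g\in G_n\times G_n$ sends $f$ to $\gamma\mapsto f(\tp g_1\gamma g_2)$. Put
\[
Z(s;\varphi,\Phi)=Z(s,W_{\varphi\nu^{-s}},\Phi,\chi)\qquad\bigl(\varphi\in C_c^\infty(\Omega_n)\bigr).
\]

\subsection{The non-archimedean case}

\begin{prop}\label{P:finite}
Let $v$ be finite. There is an admissible test function $\varphi\otimes\Phi$ such that $Z(s;\varphi,\Phi)$ is entire and has no zeros.
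\end{prop}

\begin{proof}
We use Howe vectors. Let $\varpi$ be a uniformizer of $F$ and $K_j=1+\varpi^jM_n(\cO_E)$. Since $\cO_E$ is monogenic over $\cO_F$, there is $t\in F^\times$ such that $\psi_E(t\,\cdot)$ has conductor $\varpi^{2j}\cO_E$. Put $\theta_j(k)=\psi_E(-t\sum_ik_{i,i+1})$ for $k\in K_j$, and $t_j=\diag(t^{n-1},\dots,t,1)$.

For large $j$, the $\theta_j$-eigenspace of $K_j$ in the $\psi_E^{-1}$-Whittaker model of $\pi$ is non-zero (\cite{Bar05}). Compare the two characters one column at a time, starting with the last. This shows that the restriction of an eigenfunction to $G_{n-1}$ is supported on $(N\cap G_{n-1})t_j(K_j\cap G_{n-1})$. Restriction to $G_{n-1}$ is injective on the Whittaker model. So the eigenspace is spanned by one function $W_j$, with $W_j(t_j)=1$.

Let $U$ be the matrix with ones just below the diagonal and zeros elsewhere. Choose $a\in F^\times$ with $a/\xi\in\cO_E$, and put $\gamma_0=w_n(\xi-aU)$. Then $\gamma_0$ normalizes $K_j$, and $\gamma_0U=\tp U\gamma_0$. Hence $\theta_j(\gamma_0^{-1}\,\tp k\gamma_0)=\theta_j(k)$ on $K_j$. Let $\varphi$ be supported on $\gamma_0K_j$, with $\varphi(\gamma_0k)=\theta_j(k)$. Then $\varphi$ transforms by $\theta_j\boxtimes\theta_j$ under $K_j\times K_j$, and $\pi^\vee(\varphi)\ne0$. Therefore $W_\varphi$ is a non-zero multiple of $W_j\otimes W_j$.

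Let $\Phi$ be the characteristic function of $e_n+\varpi^j\cO_D^n$. Each of the two Flicker integrands is supported on $(N\cap\GL_n(F))t_j(K_j\cap\GL_n(F))$. It is constant there for large $j$, because $\psi_E$ is trivial on $F$. So $Z(s;\varphi,\Phi)$ is a non-zero constant times an exponential.

At the point $(\gamma_0,e_n)$ we have $A=w_n$ and $X_1=X_2=a\,\tp U$, so $\Delta\in D^\times$. For large $j$ this remains true on the support of $\varphi\otimes\Phi$. By Lemma \ref{L:special}, $\varphi\otimes\Phi$ is admissible.
\end{proof}

\subsection{The archimedean case}
Let $v$ be real and $k=k_v$. With the notation \eqref{E:mu}, put
\begin{equation}\label{E:Sigma}
\Sigma_v=\bigcup_{i<j}\Bigl(\frac{3-k+|l_i-l_j|}2-a_i-a_j+\Z_{\ge0}\Bigr).
\end{equation}

\begin{prop}\label{P:real}
Let $\re(s_0)\ge1/2$ and $s_0\notin\Sigma_v$. There are $\varphi\in C_c^\infty(\Omega_n)$ and $\Phi\in\cS(D^n)$ such that $Z(s;\varphi,\Phi)$ is non-zero or has a pole at $s_0$.
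\end{prop}

We identify $H_n$ with $\GL_n(\C)$ and $D^n$ with $\C^n$ by the first component. We first treat the trivial character in place of $\chi$, and then pass to $\chi$ by a differential operator. Put $\mu_j^c(z)=\mu_j(\bar z)$.

\begin{lm}\label{L:open}
For $f\in C_c^\infty(\Omega_n)$ and $\re(s)>-2\min_j\re(a_j)$, we have
\begin{equation}\label{E:open}
Z(s,W_f,\Phi,1)=c(s)\prod_{i<j}\gamma(s,\mu_i\mu_j^c,\psi\circ\tr)^{-1}\int_{\Omega_n}f(\gamma)\mathcal F_s(\gamma,\Phi)\,d\gamma.
\end{equation}
Here $c(s)$ is entire without zeros, and $\mathcal F_s(\gamma,\Phi)$ is continuous in $(s,\gamma)$ and holomorphic in $s$. For each $s$ in this half-plane, there is $\Phi\in C_c^\infty(\C^n\setminus\{0\})$ with $\mathcal F_s(i1_n,\Phi)\ne0$.
\end{lm}

\begin{proof}
Let $\mathbf B$ and $\mathbf B^-$ be the upper and lower triangular Borel subgroups, and put $\boldsymbol\mu=\mu_1\boxtimes\dots\boxtimes\mu_n$. Realize $\pi\boxtimes\pi$ as the normalized induction of $\boldsymbol\mu\boxtimes\boldsymbol\mu$ from $\mathbf B^-\times\mathbf B$. Up to a constant, the vector attached to $f$ is the usual kernel
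\[
\kappa_f(g_1,g_2)=\int_{\mathbf B}f(\tp g_1bg_2)\boldsymbol\mu(b)^{-1}\,db,
\]
where $db$ is the geometric mean of the left and right Haar measures. Put $\mathbf 1=\tp(1,\dots,1)$. The two Borel subgroups and this vector are in general position, and
\[
\Lambda(s)=\int_{\GL_n(\C)}\kappa_f(g,\bar g)\Phi(\tp g\mathbf 1)|\det g|_D^s\,dg
\]
is the integral over the open orbit studied by Li, Liu, Su and Sun \cite{LLSS}. Suppose that all $\re(a_j)=0$ and $0<\re(s)<1$. Their theorem says that $\Lambda(s)$ converges absolutely and equals
\[
\prod_{i<j}\gamma(s,\mu_i\mu_j^c,\psi\circ\tr)\cdot Z(s,W_f,\Phi,1),
\]
up to an exponential factor which depends on the base point of the orbit and on the additive character.

Write $g=t\mathbf n\mathbf k$, with $t$ diagonal, $\mathbf n\in N^-$ and $\mathbf k\in\mathrm U(n)$. Then
\[
\kappa_f(g,\bar g)=\boldsymbol\mu(t\bar t)\int_{\mathbf B}f(\tp\mathbf k\,b\bar{\mathbf n}\,\bar{\mathbf k})\boldsymbol\mu(b)^{-1}\,db.
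\]
For $\gamma\in\Omega_n$, the matrix $\bar{\mathbf k}\gamma\,\tp\mathbf k$ lies in $\Omega_n$, so its principal minors are non-zero. It is therefore uniquely of the form $b\bar{\mathbf n}$, with $b$ and $\mathbf n$ smooth functions of $(\gamma,\mathbf k)$. Changing variables from $(b,\mathbf n)$ to $\gamma$ gives $\Lambda(s)=\int f(\gamma)\mathcal F_s(\gamma,\Phi)\,d\gamma$, where
\[
\mathcal F_s(\gamma,\Phi)=\int_{\mathrm U(n)}\mathcal J(\gamma,\mathbf k)\boldsymbol\mu(b)^{-1}\int_{(\C^\times)^n}\Phi(\tp\mathbf k\,\tp\mathbf n\,x)\prod_j|x_j|_D^{s+2a_j}\,d^\times x\,d\mathbf k
\]
and $\mathcal J>0$ is a smooth Jacobian. This integral converges locally uniformly when all $\re(s+2a_j)>0$, and is holomorphic in $s$ and the $a_j$ there. Define $W_f$ from $\kappa_f$ by the Jacquet integral. Then the left side of \eqref{E:open} is holomorphic in $s$ and the $a_j$ for $\re(s)>2\max_j|\re(a_j)|$. So \eqref{E:open} holds in general by analytic continuation.

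For $\gamma=i1_n$ we have $b=i1_n$ and $\mathbf n=1$. If $\Phi(x)=\Phi_0(\sum_jx_j\bar x_j)$, Dirichlet's integral shows that $\mathcal F_s(i1_n,\Phi)$ is a non-zero multiple of
\[
\frac{\prod_j\Gamma(s+2a_j)}{\Gamma(ns+2\sum_ja_j)}\int_0^\infty\Phi_0(\rho)\rho^{ns+2\sum_ja_j}\,\frac{d\rho}\rho.
\]
This is non-zero for a suitable $\Phi_0\in C_c^\infty(\R_{>0})$.
\end{proof}

\begin{lm}\label{L:shift}
There is $\mathcal D\in U(\mathfrak{sl}_n(\C))$, acting by holomorphic right derivatives, such that $(\mathcal DW)(g)=\det(g)W(g)$ for every $\psi_E^{-1}$-Whittaker function $W$ on $\GL_n(\C)$ and every $g\in\GL_{n-1}(\C)$.
\end{lm}

\begin{proof}
Let $E_{il}$ be the traceless part of the elementary matrix. For $i<n$ put
\[
T_i^{(1)}=E_{in},\qquad T_i^{(j)}=\sum_{l<n}E_{il}T_l^{(j-1)}.
\]
For fixed $j$, these elements transform under $\GL_{n-1}(\C)$ like the standard basis. In particular $[E_{il},T_l^{(j)}]=T_i^{(j)}$. Let $\ell(W)=W(1)$. There is $c\ne0$ such that $\ell E_{i,i+1}=c\ell$,  and $\ell E_{il}=0$ for $l>i+1$.

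We claim that $\ell T_i^{(j)}=0$ for $i<n-j$, and that $\ell T_{n-j}^{(j)}=c^j\ell$. This is clear for $j=1$. Let $j\ge2$ and $i\le n-j$. For $l\le i$, induction gives
\[
\ell E_{il}T_l^{(j-1)}=\ell T_l^{(j-1)}E_{il}+\ell T_i^{(j-1)}=0.
\]
Hence $\ell T_i^{(j)}=c\,\ell T_{i+1}^{(j-1)}$, which proves the claim. Now put
\[
\mathcal D=c^{-\binom n2}\sum_{\sigma\in S_{n-1}}\operatorname{sgn}(\sigma)\,T^{(1)}_{\sigma(n-1)}T^{(2)}_{\sigma(n-2)}\cdots T^{(n-1)}_{\sigma(1)}.
\]
By the claim, only $\sigma=1$ contributes to $\ell\mathcal D$, so $\ell\mathcal D=\ell$. Moreover $\Ad(g)\mathcal D=\det(g)\mathcal D$ for $g\in\GL_{n-1}(\C)$. The lemma follows.
\end{proof}

\begin{proof}[Proof of Proposition \ref{P:real}]
Put $s'=s+(k-1)/2$. The poles of $\prod_{i<j}\gamma(s',\mu_i\mu_j^c,\psi\circ\tr)$, as a function of $s$, lie in $\Sigma_v$. Also $\re(s_0')\ge1$. By Lemma \ref{L:open}, there are $\varphi$ supported near $i1_n$ and $\Phi\in C_c^\infty(\C^n\setminus\{0\})$ such that $Z(s',W_{\varphi\nu^{-s}},\Phi,1)$ does not vanish at $s=s_0$.

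By a partition of unity, we may assume that there is a smooth map $x\mapsto g_x\in\SL_n(\C)$, defined near the support of $\Phi$, with $\tp g_xe_n=x$. For $\re(s)\gg0$ and a suitable Haar measure $dx$,
\[
Z(s,W,\Phi,\chi)=\int_{\C^n}\Phi(x)\int_{(N\cap G_{n-1})\backslash G_{n-1}}W(gg_x,\overline{gg_x})\chi(\det g)|\det g|_D^{s-1}\,dg\,dx.
\]
Write $\Phi(x)\Ad(g_x^{-1})\mathcal D^{k-1}$ as a finite sum $\sum_p\Phi_p(x)\mathcal D_p$, with $\mathcal D_p\in U(\mathfrak{sl}_n(\C))$ and $\Phi_p$ smooth of compact support. Let $\mathcal D_p$ act through the first factor of $G_n\times G_n$. Its action on $C_c^\infty(G_n)$ does not enlarge supports, and commutes with multiplication by $\nu^{-s}$. Since $\chi(z)z^{k-1}=|z|_D^{(k-1)/2}$, Lemma \ref{L:shift} gives
\[
\sum_pZ(s;\mathcal D_p\varphi,\Phi_p)=Z(s',W_{\varphi\nu^{-s}},\Phi,1).
\]
This holds for all $s$ by continuation, so some term on the left does not vanish at $s_0$.
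\end{proof}

\section{Twisted Asai $L$-functions}\label{S:global}
We return to the global setting and assume (H1)--(H3). From now on $H_n$, $N_D$, $N$ and $N^-$ denote restricted products of the local groups, and $\chi=\prod_v\chi_v$.

\subsection{The summation formula}
Let $\cR_n(F)$ be the set of pairs $r=(P,y)$, where $P\in F[x]$ is monic and separable of degree $n$, the algebra $K=F[x]/(P)$ is totally real, and $y\in K^\times$ is totally positive. A \emph{global test function} is a product $\Psi=\prod_v\Psi_v$ of admissible test functions, almost all of them basic. Put
\[
\Theta_\chi(\Psi)=\sum_{r\in\cR_n(F)}\prod_vO_\chi(r,\Psi_v),\qquad I_\chi(t,\Psi)=\prod_vI_\chi(t,\Psi_v).
\]
The same definitions apply in every rank less than $n$.

\begin{lm}\label{L:voronoi}
In every rank at most $n$, the series $\Theta_\chi(\Psi)$ converges absolutely and
\[
\Theta_\chi(\Psi)=\Theta_\chi(\omega(w)\Psi).
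\]
This remains true for $\Psi=\prod_v\Xi_v'$, if the $\Xi_v$ are test functions, almost all basic, and each $\Xi_v'$ is admissible.
\end{lm}

\begin{proof}
If $P$ contributes, then $P(x)/P(\xi)=\det(xA+B)/\det\gamma$ for some $\gamma$ in a fixed compact subset of $\GL_n(\A_E)$. The coefficients of this polynomial lie in $E$ and in a fixed compact subset of $\A_E$. So only finitely many $P$ contribute.

Fix $P$. For almost all $v$, the function $W_{P,v}$ of Lemma \ref{L:whit} is the normalized spherical Whittaker function. By admissibility and (H3), applied to each factor of $K$, the product $W_P=\prod_vW_{P,v}$ is the Whittaker function of a smooth cusp form $f_P$ in $\tau_K$. By Lemma \ref{L:whit} and the product formula, the contributions of $P$ to the two sides are
\[
\sum_{y\in K^\times}W_P(a(y))=f_P(1),\qquad\sum_{y\in K^\times}W_P(a(y)w)=f_P(w).
\]
These sums converge absolutely, and they are equal because $w\in\GL_2(K)$.
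\end{proof}

For the moment, $\sum_t$ denotes the iterated sum $\sum_{d_n\in E^\times}\cdots\sum_{d_1\in E^\times}$ over $t=\diag(d_1,\dots,d_n)$.

\begin{thm}\label{T:sum}
For every global test function $\Psi$ of rank $n$,
\[
\sum_tI_\chi(t,\Psi)=\lambda_\infty^n\,\chi(-1)^{\binom n2}\sum_tI_{\chi^{-1}}(t,\Psi^*).
\]
\end{thm}

\begin{proof}
We first prove by induction on the rank that
\begin{equation}\label{E:theta}
\Theta_\chi(\Psi)=c_n\sum_tI_\chi(t,\Psi),
\end{equation}
where $c_n\ne0$ is independent of $\Psi$ and is the same for $\chi$ and $\chi^{-1}$. In rank one this is Lemma \ref{L:kloost}, because $I_\chi(\alpha\xi+\beta,\Psi)=0$ unless $\alpha$ is totally positive.

Let $n\ge2$. Formula \eqref{E:euclid} defines an injective map $(d,r)\mapsto r^\sharp$ from $E^\times\times\cR_{n-1}(F)$ to $F(x)$. Its image contains $\cR_n(F)$. Indeed, at each real place an element of $\cR_n(F)$ has the form $\sum_{i=1}^ny_i/(x-x_i)$ with all $y_i>0$. It has $n-1$ real zeros, and its derivative is negative at each of them. Its reciprocal is therefore $\alpha x+\beta-r_b$ with $r_b\in\cR_{n-1}(F)$.

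By Lemma \ref{L:descent}(2), we obtain
\[
\Theta_\chi(\Psi)=\pm\sum_{d\in E^\times}\Theta_\chi(\Xi_d').
\]
By Lemma \ref{L:descent}(1) and (3), $\Psi_d$ is a global test function and Lemma \ref{L:voronoi} applies to $\Xi_d'$. Using \eqref{E:detA}, \eqref{E:weil} and the product formula for $P(\xi)$, we find
\[
\Theta_\chi(\Xi_d')=\lambda_\infty^{n-1}\Theta_\chi(\Psi_d).
\]
Now apply the induction hypothesis to $\Psi_d$, and then Lemma \ref{L:kloost}, noting that $\prod_v\nu(t')_v=1$. This proves \eqref{E:theta}.

The map $r\mapsto r^*$ permutes $\cR_n(F)$. Lemmas \ref{L:voronoi} and \ref{L:dual} therefore give
\[
\Theta_\chi(\Psi)=\Theta_\chi(\omega(w)\Psi)=\lambda_\infty^n\,\chi(-1)^{\binom n2}\Theta_{\chi^{-1}}(\Psi^*).
\]
Apply \eqref{E:theta} to both ends and cancel $c_n$.
\end{proof}

\subsection{The contribution of $\pi$}
Let $\Psi=\varphi\otimes\Phi$ be a global test function. On $[G]=\GL_n(E)\backslash\GL_n(\A_E)$ we have the kernel
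\[
\mathcal K(g_1,g_2)=\sum_{\gamma\in\GL_n(E)}\varphi(\tp g_1\gamma g_2).
\]
For any smooth function $\mathcal K$ on $[G]\times[G]$, put
\[
W_{\mathcal K}(g)=\int_{(N(E)\backslash N)^2}\mathcal K(\mathbf ng)\psi_E(\mathbf n_1)\psi_E(\mathbf n_2)\,d\mathbf n.
\]
We define $Z(s,W,\Phi,\chi)$ and $\wt W$ by the adelic versions of the formulas in \S\,\ref{S:zeta}. Let $\|\cdot\|$ be an adelic height.

\begin{lm}\label{L:gauge}
Consider smooth functions $W$ on $\GL_n(\A_E)^2$ which transform on the left by $\psi_E^{-1}\boxtimes\psi_E^{-1}$. Assume that they are right invariant under a fixed open compact subgroup of the finite adelic points, and that they vanish unless $\nu(g_1g_2)$ lies in a fixed compact subset of $\R_{>0}$. Assume also that $|\mathcal DW(g)|\le c_{\mathcal D}\|g\|^M$ for all right derivatives $\mathcal D$, with fixed $M$ and $c_{\mathcal D}$. Then the integrands of $Z(0,W,\Phi,\chi^{\pm1})$ are dominated by a single integrable function. If a sequence $W_t$ satisfies these conditions with $\sum_t|\mathcal DW_t|$ in place of $|\mathcal DW|$, the same bound holds for $\sum_t|W_t|$.
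\end{lm}

\begin{proof}
Use the Iwasawa decomposition of $H_n$. As coordinates on the diagonal torus, take the simple roots and the last diagonal entry. The finite parts of these coordinates are bounded on the support of the integrand. Differentiating along the simple root vectors, and using that $\Phi$ is Schwartz, we see that the integrand decreases rapidly as any archimedean coordinate grows. In the other directions it has polynomial growth of fixed exponent. Each coordinate occurs in $\det g$ with a positive exponent. So the resulting majorant is integrable after multiplication by $|\det g|_D^\sigma$ for large $\sigma$. This factor is bounded above and below on the support of $W$.
\end{proof}

If $\varphi(h\mathbf n\cdot\gamma)\ne0$ with $h\in H_n$ and $\mathbf n\in N^-\times N^-$, then $\mathbf n\cdot\gamma$ lies in $\Omega_n$ at each real place. The leading principal minors of $\gamma$ are then non-zero, so $\gamma$ lies in $N^-(E)tN(E)$ for a unique diagonal $t$. Unfolding gives $W_{\mathcal K}=\sum_tW_t$, where $W_t(\tp h)\Phi(he_n)$ is the inner integral in the definition of $I_\chi(t,\Psi)$. Lemma \ref{L:gauge} applies to the $W_t$. Hence, with absolute convergence,
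\[
\sum_tI_\chi(t,\Psi)=Z(0,W_{\mathcal K},\Phi,\chi).
\]

The kernel attached to $\Psi^*$ is $\nu(g_1g_2)\mathcal K(\tp g_1^{-1},\tp g_2^{-1})$. Its Whittaker coefficient is $\nu(g_1g_2)\wt W_{\mathcal K}(\mathbf eg)$, where $\mathbf e=\diag(\dots,1,-1,1)$ has determinant $(-1)^{\binom n2}$. Substituting $g\mapsto\mathbf eg$ cancels the sign in Theorem \ref{T:sum}, and we obtain
\begin{equation}\label{E:kernel}
Z(0,W_{\mathcal K},\Phi,\chi)=\lambda_\infty^nZ(1,\wt W_{\mathcal K},\wh\Phi,\chi^{-1}).
\end{equation}

Let $A_G\simeq\R_{>0}$ be the group of positive scalars at infinity. It preserves $\Omega_n$, and $[G]=[G]^1\times A_G$. After twisting $\pi$ by an imaginary power of $|\det|$, which only translates $s$, we may assume that $A_G$ acts trivially on $\pi$. Let $\mathcal K_\pi$ be the projection of $\mathcal K$, in the second variable, to the closure of $\pi\otimes L^2(A_G)$.

\begin{prop}\label{P:isolate}
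The identity \eqref{E:kernel} holds with $\mathcal K_\pi$ in place of $\mathcal K$.
\end{prop}

\begin{proof}
Let $S$ be a finite set of places outside which all data are unramified. Let the spherical Hecke algebra $\mathcal H^S$ act on the vectors of $L^2([G]^1)\otimes L^2(A_G)$ which are unramified outside $S$, through the first factor. Applying an element of $\mathcal H^S$ to $\mathcal K(g_1,\cdot)$ replaces $\varphi$ by a finite sum of functions, each obtained by changing $\varphi$ outside $S$ and translating by an element of $A_G$. These again give global test functions, so \eqref{E:kernel} is preserved.

By the spectral decomposition and the classification theorem of Jacquet and Shalika \cite{JS81}, the joint eigenspace in $L^2([G]^1)$ with the Hecke eigenvalues of $\pi$ is the unramified part of $\pi$. By the spectral theorem, there is a sequence in $\mathcal H^S$, bounded in operator norm, which converges strongly to the projection onto this eigenspace. Let $\mathcal K_j$ be the corresponding transforms of $\mathcal K$.

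Every right derivative of $\mathcal K$ has $L^2$-norm $O(\|g_1\|^M)$ in the second variable, with $M$ independent of the derivative. Hecke operators commute with derivatives. So the Sobolev inequality shows that $\mathcal K_j\to\mathcal K_\pi$ pointwise, and that the $\mathcal K_j$ have uniform moderate growth with constants independent of $j$. Their level, and the range of $\nu(g_1g_2)$ on their supports, are also independent of $j$. By Lemma \ref{L:gauge} and dominated convergence, we can pass to the limit on both sides of \eqref{E:kernel}.
\end{proof}

\subsection{Proofs of Theorems A, B and C}\label{SS:proof}
For $n=1$ the statements are part of the theory of Jacquet and Langlands, so let $n\ge2$.

\begin{proof}[Proof of Theorem A]
Mellin inversion on $A_G$ gives, for every real $\sigma$,
\[
W_{\mathcal K_\pi}(g)=\frac1{2\pi i}\int_{\re(s)=\sigma}W_s(g)\nu(g_1g_2)^s\,ds,\qquad W_s=c_\pi\prod_vW_{\varphi_v\nu^{-s}}.
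\]
Here $c_\pi\ne0$, and the local factors are normalized spherical functions at the unramified places. The vector $W_s$ is entire in $s$ and rapidly decreasing in vertical strips. Put
\[
\mathcal Z(s)=Z(s,W_s,\Phi,\chi),\qquad\mathcal Z^\vee(s)=Z(1-s,\wt W_s,\wh\Phi,\chi^{-1}).
\]
These converge absolutely for $\re(s)\gg0$ and $\re(s)\ll0$, respectively.

Translating $\varphi$ by an element of $A_G$ multiplies $W_s$ by $Y^s$, where $Y>0$ is arbitrary. Proposition \ref{P:isolate} therefore gives
\[
\int_{\re(s)=\sigma}\mathcal Z(s)Y^s\,ds=\lambda_\infty^n\int_{\re(s)=-\sigma}\mathcal Z^\vee(s)Y^s\,ds
\]
for all $Y>0$ and all large $\sigma$. This function of $Y$ is both $O(Y^\sigma)$ and $O(Y^{-\sigma})$ for every large $\sigma$, so its Mellin transform is entire. Hence $\mathcal Z$ and $\mathcal Z^\vee$ extend to entire functions, and
\begin{equation}\label{E:GFE}
\mathcal Z(s)=\lambda_\infty^n\mathcal Z^\vee(s).
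\end{equation}

Let $S$ contain the real places and all places where $\pi$, $\tau$ or $\psi$ is ramified, or where $2$ or $\delta$ is not a unit. Take $\Psi_v$ basic for $v\notin S$. Then
\[
\mathcal Z(s)=c_\pi L^S(s,\As\pi\otimes\tau)\prod_{v\in S}Z(s;\varphi_v,\Phi_v),
\]
and $\mathcal Z^\vee$ has a similar factorization. Let $\re(s_0)\ge1/2$, with $s_0$ outside all the sets $\Sigma_v$. By Propositions \ref{P:finite} and \ref{P:real}, we can choose the test function so that no factor with $v\in S$ vanishes at $s_0$. It follows that $L^S(s,\As\pi\otimes\tau)$ is meromorphic on $\C$, and that its poles in $\re(s)\ge1/2$ lie in $\bigcup_{v\mid\infty}\Sigma_v$. There are only finitely many of them, since the Euler product converges for $\re(s)\gg0$.

Finally, multiply the local functional equations \eqref{E:LFE} over $v\in S$. The factors involving $\varrho\in E^\times$ have product one. The Langlands constants contribute
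\[
\prod_{v\nmid\infty}\lambda_v^{n-n^2}\cdot\lambda_\infty^{-n^2}=\lambda_\infty^{-n},
\]
which cancels the constant in \eqref{E:GFE}. Therefore
\[
L^S(s,\As\pi\otimes\tau)=\prod_{v\in S}\gamma(s,\As\pi_v\otimes\tau_v,\psi_v)\cdot L^S(1-s,\As\pi^\vee\otimes\tau).
\]
This is the functional equation.
\end{proof}

\begin{proof}[Proof of Theorem B]
The representation $\tau$ is tempered by \cite{Bla06}. So the Euler product converges absolutely for $\re(s)>1$, and no local factor has a pole in $\re(s)>0$. By the previous proof, the poles of $L(s,\As\pi\otimes\tau)$ in $\re(s)\ge1/2$ lie among the finitely many points of $\bigcup_v\Sigma_v$ with real part at most $1$. If $|l_i-l_j|\ge k_v$ throughout, then \eqref{E:Sigma} shows that there are no such points. The same statements hold for $\pi^\vee$, and the functional equation covers the half-plane $\re(s)\le1/2$.
\end{proof}

\begin{proof}[Proof of Theorem C]
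Condition (H1) holds with all $k_v=2$. Condition (H2) follows from semistability, and (H3) from Remark \ref{R:BC}(1). The representation $\pi$ is tempered at all places by \cite{Clo90} and \cite{Car12}. Since it is regular algebraic, each $l_i-l_j$ with $i\ne j$ is a non-zero even integer. Extend $\omega$ to a unitary Hecke character $\wt\omega$ of $E$. Then $\As(\pi\otimes\wt\omega)=\As\pi\otimes\omega$, and the twist does not change the differences $l_i-l_j$. Apply Theorems A and B to $\pi\otimes\wt\omega$.
\end{proof}

\begin{thebibliography}{BLGGT14}

\bibitem[BLGGT14]{BLGGT} T. Barnet-Lamb, T. Gee, D. Geraghty and R. Taylor, \emph{Potential automorphy and change of weight}, Ann. of Math. \textbf{179} (2014).

\bibitem[Bar05]{Bar05} E. M. Baruch, \emph{Bessel functions for $\GL(n)$ over a $p$-adic field}, in Automorphic representations, $L$-functions and applications: progress and prospects, de Gruyter, 2005.

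\bibitem[BP21a]{BP21a} R. Beuzart-Plessis, \emph{Archimedean theory and $\epsilon$-factors for the Asai Rankin--Selberg integrals}, in Relative trace formulas, Simons Symposia, Springer, 2021.

\bibitem[BP21b]{BP21b} R. Beuzart-Plessis, \emph{A new proof of the Jacquet--Rallis fundamental lemma}, Duke Math. J. \textbf{170} (2021); arXiv:1901.02653.

\bibitem[Bla06]{Bla06} D. Blasius, \emph{Hilbert modular forms and the Ramanujan conjecture}, in Noncommutative geometry and number theory, Vieweg, 2006.

\bibitem[Car12]{Car12} A. Caraiani, \emph{Local-global compatibility and the action of monodromy on nearby cycles}, Duke Math. J. \textbf{161} (2012).

\bibitem[CCI20]{CCI} S.-Y. Chen, Y. Cheng and I. Ishikawa, \emph{Gamma factors for Asai representations of $\GL_2$}, J. Number Theory \textbf{209} (2020).

\bibitem[Clo90]{Clo90} L. Clozel, \emph{Motifs et formes automorphes: applications du principe de fonctorialit\'e}, in Automorphic forms, Shimura varieties, and $L$-functions I, Academic Press, 1990.

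\bibitem[Die15]{Die15} L. Dieulefait, \emph{Automorphy of $\mathrm{Symm}^5(\GL(2))$ and base change}, J. Math. Pures Appl. \textbf{104} (2015); arXiv:1208.3946.

\bibitem[Fli88]{Fli88} Y. Flicker, \emph{Twisted tensors and Euler products}, Bull. Soc. Math. France \textbf{116} (1988).

\bibitem[Gar87]{Gar87} P. Garrett, \emph{Decomposition of Eisenstein series: Rankin triple products}, Ann. of Math. \textbf{125} (1987).

\bibitem[Her12]{Her12} P. E. Herman, \emph{The functional equation and beyond endoscopy}, Pacific J. Math. \textbf{260} (2012).

\bibitem[Ike01]{Ike01} T. Ikeda, \emph{On the lifting of elliptic cusp forms to Siegel cusp forms of degree $2n$}, Ann. of Math. \textbf{154} (2001).

\bibitem[Jac09]{Jac09} H. Jacquet, \emph{Archimedean Rankin--Selberg integrals}, Contemp. Math. \textbf{489}, Amer. Math. Soc., 2009.

\bibitem[JL70]{JL70} H. Jacquet and R. P. Langlands, \emph{Automorphic forms on $\GL(2)$}, Lecture Notes in Math. \textbf{114}, Springer, 1970.

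\bibitem[JR11]{JR11} H. Jacquet and S. Rallis, \emph{On the Gross--Prasad conjecture for unitary groups}, in On certain $L$-functions, Clay Math. Proc. \textbf{13}, 2011.

\bibitem[JS81]{JS81} H. Jacquet and J. Shalika, \emph{On Euler products and the classification of automorphic forms II}, Amer. J. Math. \textbf{103} (1981).

\bibitem[JZ87]{JZ87} H. Jacquet and D. Zagier, \emph{Eisenstein series and the Selberg trace formula II}, Trans. Amer. Math. Soc. \textbf{300} (1987).

\bibitem[LLSS23]{LLSS} J.-S. Li, D. Liu, F. Su and B. Sun, \emph{Rankin--Selberg integrals for principal series representations}, Forum Math. \textbf{35} (2023).

\bibitem[PSR87]{PSR87} I. Piatetski-Shapiro and S. Rallis, \emph{Rankin triple $L$ functions}, Compositio Math. \textbf{64} (1987).

\bibitem[Sak19]{Sak19} Y. Sakellaridis, \emph{Beyond endoscopy for the relative trace formula II: global theory}, J. Inst. Math. Jussieu \textbf{18} (2019).

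\bibitem[Sha88]{Sha88} F. Shahidi, \emph{On the Ramanujan conjecture and finiteness of poles for certain $L$-functions}, Ann. of Math. \textbf{127} (1988).

\bibitem[Zha21]{Zha21} W. Zhang, \emph{Weil representation and arithmetic fundamental lemma}, Ann. of Math. \textbf{193} (2021).

\end{thebibliography}
\end{document}
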